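\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Ss}{\mathcal{S}}

\begin{document}

\title{Polynuclear growth and Tracy--Widom exit times for a small noise reaction diffusion equation on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equation $\partial_tu=\partial_x^2u+f(u)+\sqrt\e\,\xi$ on the whole line, where $\xi$ is space-time white noise and $f$ is the force of a tilted periodic potential. The driven sine-Gordon equation is the main example. In finite volume, Freidlin--Wentzell theory reduces such an equation to a Markov chain on the wells of the potential. We prove that in infinite volume the chain is replaced by the polynuclear growth model. The solution can be coupled with this model so that the two stay within a bounded distance while exponentially many wells are crossed. As a consequence, the exit time from the first $m$ wells has Tracy--Widom fluctuations of order $m^{1/3}$, and the rescaled solution converges to the Airy$_1$ process. We also prove the formula of B\"uttiker and Landauer for the drift velocity, with time sent to infinity before the noise is sent to zero. Its Arrhenius exponent is one half of the nucleation cost.
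\end{abstract}

\section{Introduction}

This work concerns the long time behavior of a small noise stochastic partial differential equation whose spatial domain is the whole line. For a finite dimensional diffusion, the theory of Freidlin and Wentzell \cite{FW} gives the exit time from a well as $e^{V/\e}$, with $V$ a quasipotential. On such time scales it reduces the dynamics to a Markov chain on the wells. The exit theory was extended to equations on bounded domains by Faris and Jona-Lasinio \cite{FJL} and Freidlin \cite{Fr}. Budhiraja, Dupuis and Salins \cite{BDS} obtained it for a general class of Banach space valued equations from a large deviation principle that is uniform over bounded sets. Later work treats domains whose boundary contains saddles \cite{SaSp} and identifies prefactors \cite{Bar,BG,BrDG,La}.

These are finite volume results. In \cite{BDS} this is encoded in the compactness of the semigroup, and the restriction is essential. On the line, with translation invariant noise, the solution leaves every bounded subset of $L^\infty$ at once. Every event of finite cost happens somewhere, and a region may leave its well because a front arrives from far away. One must then ask what replaces the Markov chain, and what the exit times are. We answer both questions for
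\begin{equation}\label{eq:spde}
\partial_tu=\partial_x^2u+f(u)+\sqrt\e\,\xi,\qquad t>0,\ x\in\R,
\end{equation}
where $\xi$ is space-time white noise and $f$ is periodic with positive mean and stable zeros at the integers.

Equation \eqref{eq:spde} is a standard model for dislocation glide and for long Josephson junctions, and physicists have long predicted its behavior. According to B\"uttiker and Landauer \cite{BL}, the noise creates pairs of kinks at a rate $\lambda$ per unit length. The kinks travel at a speed $c$ and annihilate when they meet, and the resulting drift velocity is $\sqrt{2c\lambda}$; see also \cite{BBLT}. This kink gas is the polynuclear growth (PNG) model. Krug and Spohn \cite{KS} used it to predict that \eqref{eq:spde} has Kardar--Parisi--Zhang (KPZ) fluctuations. The PNG model has since been solved \cite{BR,PS,BFS,DV,MQR}. To our knowledge, it has not been derived from \eqref{eq:spde}.

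We give such a derivation. Let $V$ be the cost of creating a critical droplet. Theorem \ref{thm:main} couples $u$ with a PNG process of rate $\lambda_\e=e^{-(V+o(1))/\e}$ and speed $c_\e\to c$. One well is crossed in a time of order $\ell_\e=e^{(V/2+o(1))/\e}$, and the coupling lasts for the exponentially longer time $e^{a/\e}\ell_\e$, with $a>0$. This is long enough for KPZ behavior to appear. If $\tau_m$ is the first time at which the solution started from $0$ reaches height $m$ at the origin, then for $1\ll m\le e^{a/\e}$
\[
\tau_m\approx\ell_\e\Big(\frac m2-\frac{m^{1/3}}4\chi\Big),
\]
where $\chi$ has the GOE Tracy--Widom distribution (Theorem \ref{thm:kpz}). A Markov chain on the wells would give Gaussian fluctuations of order $m^{1/2}$. Theorem \ref{thm:drift} proves the B\"uttiker--Landauer formula for the limit $t\to\infty$ at fixed small $\e$.

The closest rigorous results that we know are of two kinds. For the Ising model in infinite volume, the time of a single transition by nucleation and growth was found on the logarithmic scale in \cite{DS,ScSh,CM}. The corresponding picture for bistable equations on long intervals is discussed in \cite{VW}. The reduction of the Arrhenius exponent by a dimensional factor is taken from this circle of ideas. Separately, KPZ behavior has been obtained for stochastic equations through the KPZ equation, in weakly asymmetric regimes \cite{HQ,QS}. In our regime the asymmetry is fixed, and the integrable model is produced by large deviations.

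A large deviation principle determines rates only up to factors $e^{o(1/\e)}$. To detect fluctuations of order $m^{1/3}$ at exponentially large $m$, we need the nucleation rate and the kink speed with exponentially small relative errors. We therefore define both quantities implicitly, and use large deviations to discard exceptional configurations. There are three main points.

First, the solution could stay near a critical droplet for a long time, so that nucleation would not be a local function of the noise. We exclude this by showing that any fluctuation that fails to die out can be made supercritical at arbitrarily small cost. This is related to the sharp threshold theorem of Zlato\v s \cite{Zl}, and it takes the place of the regularity assumptions on the quasipotential in \cite{BDS}.

Second, the comparison principle traps a kink between two random walks. A Girsanov coupling shows that their drifts agree up to an exponentially small error.

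Third, these estimates are joined by a block argument, as in \cite{DN}, that is uniform over the initial data of each block. An exponential moment bound in the spirit of greedy lattice paths \cite{Mar} then gives the passage to infinite time.

We do not compute the prefactor of $\lambda_\e$ or optimize $a$, and we treat only additive noise. KPZ fluctuations as $t\to\infty$ at fixed $\e$ remain open.

Section \ref{S:assum} contains the assumptions and Section \ref{S:main} the main results. In Section \ref{S:proof} we deduce Theorem \ref{thm:main} from four local results, which are proved in Sections \ref{S:prelim}--\ref{S:kink}. Section \ref{S:drift} treats the drift, Section \ref{S:exit} the fluctuations and exit times, and Section \ref{S:example} the sine-Gordon equation. Appendix \ref{S:app} is about the deterministic equation.

We write $I(x,\rho)\doteq[x-\rho,x+\rho]$, and $G_t$ for the heat kernel of $\partial_x^2$. The \emph{cost} of a control $g\in L^2(\R^2)$ is $\frac12\|g\|_2^2$. Constants $C$ do not depend on $\e$ and may change from line to line. Estimates are asserted for all sufficiently small $\e$.

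\section{Assumptions}\label{S:assum}

The following assumption is in force throughout.

\begin{assumption}\label{assum:f}
The function $f\in C^2(\R)$ has period $1$, and its only zeros in $[0,1)$ are $0$ and $\theta$. Moreover $f'(0)<0<f'(\theta)$ and $\int_0^1f>0$.
\end{assumption}

Let $A\doteq\sup|f'|$ and $F(u)\doteq\int_0^uf$. Let $b$ be the zero of $F$ in $(\theta,1)$. Then $F\le0$ on $(-\infty,b]$, and we set
\begin{equation}\label{eq:V}
V\doteq4\int_0^b\sqrt{-2F(u)}\,du .
\end{equation}
There is a unique speed $c>0$ for which $U''+cU'+f(U)=0$ has a decreasing solution with $U(-\infty)=1$ and $U(\infty)=0$ \cite{FM}. The traveling wave $U(x-ct)$ is called a \emph{kink}.

Let $\Gamma(t,x)\doteq e^{-t}G_t(x)\one_{t>0}$, and let $Z\doteq\sqrt\e\,\Gamma*\xi$, with convolution in space and time. This is a continuous stationary Gaussian field, and
\begin{equation}\label{eq:tail}
\Pro\Big(\sup_{[0,1]^2}|Z|>\alpha\Big)\le Ce^{-\alpha^2/(C\e)},\qquad\alpha>0.
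\end{equation}
A field $u$ is a mild solution of \eqref{eq:spde} exactly when $v\doteq u-Z$ is a mild solution of
\begin{equation}\label{eq:v}
\partial_tv=\partial_x^2v+f(v+Z)+Z .
\end{equation}
Since $f$ is bounded and Lipschitz, \eqref{eq:v} defines the solution pathwise, simultaneously for all starting times and all measurable data of at most linear growth. It depends only on the noise after the starting time and has the strong Markov property. If $u$ is a solution, so is $u+k$ for $k\in\Z$. Any two solutions satisfy
\begin{equation}\label{eq:comp}
u(t)-u'(t)\le e^{A(t-t_0)}G_{t-t_0}*\big(u(t_0)-u'(t_0)\big)_+,\qquad t>t_0 .
\end{equation}

\begin{definition}
Let $\Pi$ be a Poisson process of intensity $\lambda$ on $(0,\infty)\times\R$, and let $h_0:\R\to\Z$ be bounded and upper semicontinuous. The \emph{PNG process} with rate $\lambda$, speed $c'$ and initial height $h_0$ is
\[
h(t,x)\doteq\max_\pi\big\{h_0(\pi(0))+\#\{s\in(0,t]:(s,\pi(s))\in\Pi\}\big\},
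\]
where $\pi$ runs over the $c'$-Lipschitz paths on $[0,t]$ with $\pi(t)=x$. We write $\mathfrak h$ for the process with $\lambda=2$, $c'=1$ and $h_0=0$.
\end{definition}

\section{Main Results}\label{S:main}

\begin{theorem}\label{thm:main}
There are constants $a>0$ and $K_0<\infty$, and numbers $\lambda_\e,c_\e>0$ with
\[
\lim_{\e\to0}\e\log\lambda_\e=-V,\qquad\lim_{\e\to0}c_\e=c,
\]
such that the following holds for all small $\e$. Put $\ell_\e\doteq\sqrt{2/(c_\e\lambda_\e)}$ and $T\doteq e^{a/\e}$. Let $h_0$ be an upper semicontinuous, integer valued step function with at most $T$ jumps. Suppose that the jumps have size one and are at least $\ell_\e/T$ apart. Then the solution $u$ of \eqref{eq:spde} with $u(0)=h_0$ can be coupled with the PNG process $h$ with rate $\lambda_\e$, speed $c_\e$ and initial height $h_0$ so that
\begin{equation}\label{eq:main}
\Pro\Big(\sup_{0\le t\le T\ell_\e,\ |x|\le T\ell_\e}|u(t,x)-h(t,x)|>K_0\Big)\le e^{-a/\e}.
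\end{equation}
\end{theorem}

Every limit theorem for PNG with a diverging height scale therefore carries over to \eqref{eq:spde}, provided it involves only the window and the initial data allowed above. This applies also to joint laws at several times. In the next two theorems $u(0)=0$.

\begin{theorem}\label{thm:drift}
For every $\beta>0$ there is $\e_0>0$ such that for $\e<\e_0$, almost surely,
\[
(1-\beta)\sqrt{2c\lambda_\e}\le\liminf_{t\to\infty}\frac{u(t,0)}t\le\limsup_{t\to\infty}\frac{u(t,0)}t\le(1+\beta)\sqrt{2c\lambda_\e}.
\]
In particular the drift velocity is $e^{-(V/2+o(1))/\e}$.
\end{theorem}

Let $\mathcal A_1$ be the Airy$_1$ process and $F_1$ the GOE Tracy--Widom distribution function. They are normalized so that $\Pro(\mathcal A_1(0)\le s)=F_1(2s)$.

\begin{theorem}\label{thm:kpz}
As $\e\to0$, the following hold in the sense of finite dimensional distributions.
\begin{enumerate}[(a)]
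\item The field $u(\ell_\e t,c_\e\ell_\e x)$, $t>0$, $x\in\R$, converges to $\mathfrak h(t,x)$.
\item If $t_\e\to\infty$ and $t_\e\le e^{a/\e}$, then
\[
t_\e^{-1/3}\Big(u\big(\ell_\e t_\e,\,c_\e\ell_\e t_\e^{2/3}x\big)-2t_\e\Big)\Longrightarrow2^{1/3}\mathcal A_1(2^{-2/3}x).
\]
\item Let $\tau_m\doteq\inf\{t:u(t,0)\ge m\}$. If $m=m_\e\to\infty$ and $m\le e^{a/\e}$, then for every $s\in\R$
\[
\Pro\Big(\frac{\tau_m}{\ell_\e}>\frac m2-\frac{m^{1/3}}4s\Big)\longrightarrow F_1(s).
\]
\end{enumerate}
\end{theorem}

\section{Proof of Theorem \ref{thm:main}}\label{S:proof}

Fix $\gamma>0$ and $\delta_*\in(0,\theta/2)$ such that $f'\le-\gamma$ on $[-\delta_*,\delta_*]$. We choose positive constants $\delta_0,\delta,\kappa$ in this order. Each is sufficiently small in terms of $f$ and the earlier ones. In particular $\delta_0\le\delta_*/8$ and $1-4\delta_0>b$. Put
\[
S\doteq\lceil e^{\kappa/\e}\rceil,\qquad n\doteq S^3,\qquad H\doteq e^{V/\e},\qquad C_1\doteq\lceil A\rceil+3 .
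\]
By \eqref{eq:tail} we can take $\kappa$ so small that
\begin{equation}\label{eq:kappa}
n^{10}\le H,\qquad\Pro\big(|Z|\le\delta/2\text{ on }[0,2n^3]^2\big)\ge1-1/n .
\end{equation}
Lemma \ref{lem:linger} will provide an integer $r=r_\e$ with
\[
r\ge\e^{-4},\qquad\e\log r\to0 .
\]
Thus $e^{-r}$ is smaller than any power of $1/H$, while any power of $r$ is smaller than any positive power of $S$. We put $W\doteq r^4n$.

An event is \emph{negligible} if its probability is $O(H^{-10})$. A \emph{cell} is a closed unit square with corners in $\Z^2$. It is \emph{bad} if $|Z|>\delta$ somewhere on it. A set is \emph{quiet} if $|Z|\le\delta$ on it. A point $(t,x)\in\Z\times\R$ is \emph{clean} if $[t-r,t]\times I(x,r^3)$ is quiet.

In Sections \ref{S:proof}--\ref{S:kink}, the points $(t,x)$ under consideration lie in $[0,H/2]\times I(0,H/2)$. A \emph{solution} means a solution of \eqref{eq:spde} started at a time in $[0,H/2]$ from data bounded by $H$.

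The next definition describes nucleation in terms of the noise alone. The constant $R$ comes from Lemma \ref{lem:barrier}.

\begin{definition}\label{def:site}
For $z=(t,x)\in\Z^2$, let $\varphi_z$ solve \eqref{eq:spde} from the constant $-\delta_0$ at time $t$, with $\xi$ replaced by its restriction to $[t,t+r^2]\times I(x,r^3)$. We call $z$ a \emph{site} if $\varphi_z(t')\ge1-2\delta_0$ on $I(x',R)$ for some $t'\in[t,t+r^2]$ and $x'\in I(x,r^2)$.
\end{definition}

The following three results are proved in Sections \ref{S:prelim} and \ref{S:nuc}.

\begin{theorem}\label{thm:q}
The probability $q$ that a given point of $\Z^2$ is a site satisfies $\e\log q\to-V$.
\end{theorem}

\begin{theorem}\label{thm:flat}
There are integers $N,K$ such that the following hold outside a negligible event, for all solutions $u$, all $k\in\Z$ and all $t_0\le t$. Here $s\doteq t-t_0$.
\begin{enumerate}[(a)]
\item Every rectangle in $[-H,H]^2$ with sides at most $n^3$ meets at most $N$ bad cells.
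\item Let $s\le2n^2$. If $u(t_0)\le k+\delta_0$ on $I(x,C_1(s+r))$, then $u(t,x)\le k+K$. If $u(t_0)\ge k-\delta_0$ there, then $u(t,x)\ge k-K$.
\item Let $(t,x)$ be clean and $r\le s\le3n$. If $u(t_0)\ge k-\delta_0$ on $I(x,r^3s)$, then $u(t,x)\ge k-\delta_0$.
\item Let $(t,x)$ be clean and $r^2\le s\le2n$. Suppose that $[t_0,t_0+r^2]\times I(x,r^3s)$ is quiet and that $[t_0,t]\times I(x,r^3s)$ contains no site. If $u(t_0)\le k+\delta_0$ on $I(x,r^3s)$, then $u(t,x)\le k+\delta_0$.
\item Let $(t_0,x_0)$ be a site and let $(t,x)$ be clean, with $n^2/2\le s\le2n^2$ and $|x-x_0|\le3W$. If $u(t_0)\ge k-\delta_0$ on $I(x_0,r^3)$ and $u\ge k-K$ on $[t_0,t]\times I(x_0,3n^2)$, then $u(t,x)\ge k+1-\delta_0$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:double}
Let $(t_0,x_0)\in\Z^2$ and $m\in\{0,1\}$. Let $\varphi$ be the solution started from the constant $\delta_0$ at time $t_0$. With probability at least $1-2H^{-0.8(m+1)}$, we have $\varphi\le m+3\delta_0/4$ at every clean point of $[t_0+r,t_0+10n]\times I(x_0,1)$.
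\end{theorem}

The last ingredient, proved in Section \ref{S:kink}, gives the kink speed to exponential accuracy.

\begin{theorem}\label{thm:kink}
There are numbers $c_\e\to c$ such that, with $c^\pm\doteq c_\e\pm S^{-1/2}$, the following hold outside a negligible event. Let $u$ be a solution, $k\in\Z$ and $(t,x)$ a clean point. Let $t_0\in[t-2n,t-n]$ be an integer such that $[t_0,t_0+r^2]\times I(x,W)$ is quiet.
\begin{enumerate}[(a)]
\item If $u(t_0,y)\ge k+\one\{y\le x-c^-(t-t_0)\}-\delta_0$ for $y\in I(x,W)$, then $u(t,x)\ge k+1-\delta_0$.
\item If $u(t_0,y)\le k+\one\{y\le x-c^+(t-t_0)\}+\delta_0$ for $y\in I(x,W)$, and $[t_0,t]\times I(x,W)$ contains no site, then $u(t,x)\le k+\delta_0$.
\end{enumerate}
The mirror images of these statements hold as well.
\end{theorem}

We also use the local comparison inequality \eqref{eq:local} from Section \ref{S:prelim}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
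We may assume that $\min h_0=0$. Take $a\doteq\kappa/20$, so that $T\le S^{1/20}$.

\emph{Step 1: the coupling.} Tile $[0,\infty)\times\R$ by squares of side $n$. The \emph{core} of a square consists of the lattice points $(t,x)$ for which $[t,t+r^2]\times I(x,r^3)$ lies in the square. Call a square \emph{occupied} if its core contains a site. Different squares are occupied independently, with a common probability $p$.

Lattice points at distance $3r^3$ or more from each other are sites independently, and $n^2q\to0$. Hence $r^{-7}n^2q\le p\le n^2q$. Define
\[
\lambda_\e\doteq-n^{-2}\log(1-p).
\]
By Theorem \ref{thm:q}, $\e\log\lambda_\e\to-V$. We can construct a Poisson process $\Pi$ of intensity $\lambda_\e$ that has points in exactly the occupied squares. Let $h$ be the corresponding PNG process. Write $\ell\doteq\ell_\e$ and $\Delta\doteq\ell S^{-1/3}$, and let
\begin{align*}
\D&\doteq\{0\le t\le T\ell,\ |x|\le r^5(2T\ell-t)\},\\
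\D'&\doteq\{0\le t\le2T\ell,\ |x|\le r^5(4T\ell-t)\}.
\end{align*}

A \emph{source} is one of the following.
\begin{itemize}
\item A point $z_j=(t_j,x_j)$ of $\Pi\cap\D'$. Its level is $k_j\doteq h(z_j)$. Its cone $C_j$ has sections $I(x_j,c_\e(t-t_j))$ for $t\ge t_j$.
\item A component $[\alpha,\beta]$ of $\{h_0\ge k\}$, where $k\ge0$ and the endpoints may be infinite. Its level is $k_j\doteq k$. Its cone $C_j$ has sections $[\alpha-c_\e t,\beta+c_\e t]$.
\end{itemize}
For $z\in\D'$, the height $h(z)$ is the largest level of a source whose cone contains $z$. Each source of level $k\ge1$ lies in the cone of a source of level $k-1$, which we call its \emph{parent}.

\emph{Step 2: exceptional events.} We discard the negligible events above and the following four events. Note that $q|\D'|\le T^2S^{o(1)}$.
\begin{enumerate}[(i)]
\item Some site in $\D'$ lies in no core. This has probability at most $T^2S^{o(1)}/n$.
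\item For some site $(t,x)\in\D'$, the set $[t-r,t]\times I(x,2r^3)$ is not quiet. Being a site depends on the noise after time $t$, and this quietness on the noise before. By \eqref{eq:kappa} the same bound applies.
\item The conclusion of Theorem \ref{thm:double} fails with $m=1$ at a lattice point of $\D'$, or with $m=0$ at a lattice point of $\D'$ with $t_0=0$. Since $\ell=H^{1/2+o(1)}$, this has probability at most $H^{-1/4}$.
\item A point of $\Pi\cap\D'$ lies within $\Delta$ of the line $\{t=0\}$ or of the boundary of the cone of another source. The expected number of sources is at most $Cr^5T^2$. So this has probability at most $Cr^5T^2\lambda_\e\Delta T\ell\le S^{-1/6}$.
\end{enumerate}
The total probability is less than $1/T$.

\emph{Step 3: envelopes.} Define sets $C_j^-\subset C_j\subset C_j^+$ by their sections at time $t$. For a point source, the sections of $C_j^+$ and $C_j^-$ are respectively
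\[
I\big(x_j,3W+c^+(t-t_j+n)\big),\ \ t\ge t_j-n;\qquad I\big(x_j,W+c^-(t-t_j-n^2)\big),\ \ t\ge t_j+n^2 .
\]
For an interval source, the section of $C_j^\pm$ is $[\alpha\mp3W-c^\pm t,\ \beta\pm3W+c^\pm t]$.

Let $h^-(z)\doteq\max\{k_j:z\in C_j^-\}$. Let $B_k(t)$ be the union of the time $t$ sections of the $C_j^+$ with $k_j\ge k$, together with all gaps of length at most $2W$ in this union. Let $h^+(t,x)\doteq\max\{k:x\in B_k(t)\}$.

Up to time $2T\ell$, the boundaries of $C_j^\pm$ are within $O(S^{-1/2}T\ell+n^2)=o(\Delta)$ of the boundary of $C_j$. Also $n^3=o(\Delta)$ and $\Delta=o(\ell/T)$. Hence (iv) and the spacing of the jumps of $h_0$ give two properties in the strip $0\le t\le2T\ell$.
\begin{enumerate}
\item[(P1)] If $i$ is the parent of $j$, then the $n^3$-neighborhood of $C_j^+$ is contained in $C_i^-$.
\item[(P2)] If $z_j$ is a point source, then $h^+=h^-=k_j-1$ at all points within $n^3$ of $z_j$ whose time is less than $t_j-n$.
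\end{enumerate}

\emph{Step 4: induction.} We claim that every clean $z=(t,x)\in\D$ with $t\ge r$ satisfies
\begin{equation}\label{eq:ind}
h^-(z)-\delta_0\le u(z)\le h^+(z)+\delta_0 .
\end{equation}
If $t\le3n$, then $h^-(z)\le h_0\le h^+(z)$ on $I(x,W)$. The lower bound follows from Theorem \ref{thm:flat}(c). The upper bound follows from \eqref{eq:local} and Theorem \ref{thm:double} with $m=0$.

Let $t>3n$, and assume \eqref{eq:ind} at earlier times. By Theorem \ref{thm:flat}(a) there is an integer $t_0\in[t-2n,t-n]$ such that
\begin{equation}\label{eq:t0}
[t_0-r^2,t_0+r^2]\times I(x,2W)\text{ is quiet}.
\end{equation}
The points of $\{t_0\}\times I(x,W)$ are then clean and lie in $\D$, so they satisfy \eqref{eq:ind}.

For the upper bound put $k\doteq h^+(z)$. Suppose first that $[t_0,t]\times I(x,W)$ contains no site. The point $x$ lies in a gap of $B_{k+1}(t)$ that is longer than $2W$. The gap of $B_{k+1}(t_0)$ around $x$ contains the $c^+(t-t_0)$-neighborhood of that gap. Hence $I(x,W)$ meets $B_{k+1}(t_0)$ on at most one side of $x$, and only at distance $c^+(t-t_0)$ or more. By (P1) it does not meet $B_{k+2}(t_0)$. Theorem \ref{thm:kink}(b), or its mirror image, gives $u(z)\le k+\delta_0$.

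Suppose next that this rectangle contains a site. By (i), the square of the site contains a source $z_j$. Then $t_j-n<t<t_j+3n$ and $|x-x_j|\le W+n$, so $z\in C_j^+$ and $k\ge k_j$. Choose an integer $t_1\in[t_j-3n,t_j-2n]$ that satisfies \eqref{eq:t0} in place of $t_0$. By (P2) and the induction hypothesis, $u(t_1)\le k_j-1+\delta_0$ on $I(x,W)$. Now \eqref{eq:local} and Theorem \ref{thm:double} with $m=1$ give $u(z)\le k_j+\delta_0$.

For the lower bound put $k\doteq h^-(z)$, and choose $j$ with $k_j=k$ and $z\in C_j^-$. Suppose first that the section of $C_j^-$ at time $t_0$ is nonempty. It is an interval of length at least $2W$ within distance $c^-(t-t_0)$ of $x$. So it contains $[x-W,x-c^-(t-t_0)]$ or the mirror image of this interval about $x$. By (P1), $h^-(t_0,\cdot)\ge k-1$ on $I(x,W)$. Theorem \ref{thm:kink}(a) gives $u(z)\ge k-\delta_0$.

If the section is empty, then $z_j$ is a point source, $0\le t-t_j-n^2\le2n$ and $|x-x_j|\le2W$. Let $(t',x')$ be a site in the square of $z_j$. Choose an integer $t_1\in[t_j-3n,t_j-2n]$ such that $[t_1-r,t_1]\times I(x_j,2rn^2)$ is quiet. By (P2) and the induction hypothesis, $u(t_1)\ge k-1-\delta_0$ on $I(x_j,rn^2)$. Theorem \ref{thm:flat}(b) then gives $u\ge k-1-K$ on $[t',t]\times I(x',3n^2)$.

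By (ii), the points of $\{t'\}\times I(x',r^3)$ are clean. Since $h^-\ge k-1$ there by (P1), the induction hypothesis gives $u\ge k-1-\delta_0$ at these points. Theorem \ref{thm:flat}(e) yields $u(z)\ge k-\delta_0$. This proves \eqref{eq:ind}.

\emph{Step 5: conclusion.} Let $z=(t,x)$ be any point of $\D$. By (P1), we have $h(z)-1\le h^-\le h^+\le h(z)+1$ within distance $n^2$ of $z$. Take $t_0$ as in \eqref{eq:t0} if $t>3n$, and $t_0=0$ otherwise. Then $|u(t_0)-h(z)|\le1+\delta_0$ on $I(x,W)$. Theorem \ref{thm:flat}(b) gives $|u(z)-h(z)|\le K+1$. This proves \eqref{eq:main} with $K_0=K+1$.
\end{proof}

\section{Preliminary Estimates}\label{S:prelim}

The results of this section hold for any $r\in[\e^{-4},S]$, with constants that do not depend on $r$.

\subsection{The noise}

\begin{lemma}\label{lem:iso}
Let $Q$ be a rectangle with $\Pro(|Z|\le\alpha\text{ on }Q)\ge1/2$, and let $M>0$. With probability at least $1-e^{-M/\e}$ there is a control $g$ of cost at most $M$ such that $|Z-\Gamma*g|\le\alpha$ on $Q$.
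\end{lemma}

\begin{proof}
The Gaussian isoperimetric inequality \cite{Bor} implies the following. If a set of probability at least $1/2$ is enlarged by the Cameron--Martin ball of radius $\rho$, the result has probability at least $1-e^{-\rho^2/2}$. Take $\rho=\sqrt{2M/\e}$.
\end{proof}

\begin{lemma}\label{lem:sparse}
There is $K_1$ such that, outside an event of probability $H^{-11}$,
\begin{equation}\label{eq:Zbound}
|Z(t,x)|\le\tfrac12K_1(1+|x|/H)\qquad\text{for }|t|\le H,\ x\in\R .
\end{equation}
For every $\alpha>0$ there is $N(\alpha)$ with the following property. Suppose that $\rho\ge4$ and $\Pro(|Z|\le\alpha/2\text{ on }[0,2\rho]^2)\ge1/2$. Then, outside an event of probability $H^{-11}$, each rectangle in $[-H,H]^2$ with sides at most $\rho$ meets at most $N(\alpha)$ cells on which $\sup|Z|>\alpha$.
\end{lemma}

\begin{proof}
The first statement follows by summing \eqref{eq:tail} over cells. For the second, note that $\sum_Q\|\Gamma\|_{L^2(Q)}<\infty$, where $Q$ runs over the cells. The Cauchy--Schwarz inequality on each cell and Young's inequality for sequences give
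\[
\sum_Q\sup_Q|\Gamma*g|^2\le C\|g\|_2^2 .
\]
So if $g$ has cost at most $14V$, then $|\Gamma*g|$ exceeds $\alpha/2$ on at most $CV/\alpha^2$ cells. Apply Lemma \ref{lem:iso} with $M=14V$ to the $O(H^2)$ lattice translates of $[0,2\rho]^2$.
\end{proof}

Let $\G$ be the event that \eqref{eq:Zbound} holds and that the second conclusion holds with $\alpha=\delta$ and $\rho=n^3$. Put $N\doteq N(\delta)$. By \eqref{eq:kappa} the complement of $\G$ is negligible, which proves Theorem \ref{thm:flat}(a). On $\G$, equation \eqref{eq:v} shows that every solution satisfies
\begin{equation}\label{eq:tame}
|u(t,x)|\le C(H+|x|),\qquad t\le H .
\end{equation}

\subsection{Comparison}

\begin{lemma}\label{lem:LC}
Let $w\le M$ on $[t_0,t_0+s]\times I(x,\rho)$, where $M>0$. Suppose that $\partial_tw\le\partial_x^2w+\alpha w$ wherever $w>0$, with $|\alpha|\le A$. If $w(t_0)\le w_0$ for a constant $w_0\ge0$, then
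\[
w(t_0+s,x)\le e^{\alpha s}w_0+2Me^{(A+1)s-\rho}.
\]
\end{lemma}

\begin{proof}
Compare $w(t,y)$ with $e^{\alpha(t-t_0)}w_0+2Me^{(A+1)(t-t_0)-\rho}\cosh(y-x)$.
\end{proof}

On $\G$, \eqref{eq:tame} allows the choice $M=e^r$ for differences of solutions. The last term is then at most $e^{-r}$ when $\rho\ge C_1(s+r)$. In particular
\begin{equation}\label{eq:local}
u(t_0)\le u'(t_0)\text{ on }I(x,C_1(s+r))\quad\Longrightarrow\quad u(t_0+s,x)\le u'(t_0+s,x)+e^{-r}.
\end{equation}

Next suppose that $|Z|\le\delta'\le\delta$ on $[t_0,t_0+s]\times I(x,\rho)$. On this set $v=u-Z$ solves the deterministic equation up to an error bounded by $(A+1)\delta'$. We compare $v-k$ with a solution of $\dot y=-\gamma y+(A+1)\delta'$. If $u(t_0)\le k+\alpha$ on $I(x,\rho)$, with $0\le\alpha\le5\delta_0$, this gives
\begin{equation}\label{eq:relax}
u(t_0+s,x)\le k+\alpha e^{-\gamma s}+C\delta'+2Me^{(A+1)s-\rho}.
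\end{equation}
Here $M\ge1$ is a bound for $u-k+1$ on the rectangle. The constant $C$ depends only on $f$, and we take $\delta$ so small that $C\delta\le\delta_0/8$. The symmetric lower bound holds too.

\begin{proof}[Proof of Theorem \ref{thm:flat}(b)]
Fix an integer $M\ge K_1+\sup|f|+1$. Let $y(t_0)=k+M+\delta_*$. Let $y$ increase linearly by $M$ across each of the at most $N$ unit time intervals in which $[t_0,t]\times I(x,C_1(s+r))$ is not quiet, and let $y$ be constant otherwise.

Where $y$ is constant it lies in $\Z+\delta_*$, so $f(y)+(A+1)\delta\le0$. Thus $y$ is a supersolution of \eqref{eq:v} on the rectangle. Lemma \ref{lem:LC} gives the upper bound with $K=(N+2)M+2$. The lower bound is proved in the same way.
\end{proof}

The next lemma says that a bounded number of bad cells cannot destroy a large droplet.

\begin{lemma}\label{lem:barrier}
There are constants $R,D$ such that the following holds on $\G$. Let $s\doteq t-t_0\in[D^2,2n^2]$. Suppose that $u\ge k-K-1$ on $[t_0,t]\times I(x_0,s)$ and that $u(t_0)\ge k-3\delta_0$ on $I(x_0,R)$. If $|x-x_0|\le s/D$ and $[t-D,t]\times I(x,D)$ is quiet, then $u(t,x)\ge k-\delta_0$.
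\end{lemma}

\begin{proof}
Take $k=0$. Since $1-4\delta_0>b$, we have $F(y)<F(-4\delta_0)$ for $y<-4\delta_0$. So there is $\mu>0$, depending only on $f$ and $\delta_0$, with
\[
\int_y^{-4\delta_0}f\ge2\mu(-4\delta_0-y),\qquad y\le-4\delta_0 .
\]
The solution of $\omega''+f(\omega)=\mu$ with $\omega(0)=-4\delta_0$ and $\omega'(0)=0$ therefore decreases to $-\infty$ on $[0,\infty)$. Choose $L$ with $\omega(L)\le-K-2$. Choose $\nu_0\in(0,1/2]$ with $\nu_0\sup_{[0,L]}|\omega'|\le\mu/2$. We require $(A+1)\delta\le\mu/2$.

For $\nu\in\{0,\nu_0\}$ consider
\[
\Psi(\tau,y)\doteq\omega\big((|y-y_1|-\nu(\tau-t_1))_+\big)\quad\text{on}\quad\{\tau\ge t_1,\ |y-y_1|\le L+\nu(\tau-t_1)\}.
\]
It satisfies $\partial_\tau\Psi\le\partial_y^2\Psi+f(\Psi)-\mu/2$. As long as this region is quiet, $\Psi$ is a subsolution of \eqref{eq:v} that lies below $v$ on the lateral boundary. So the inequality $v\ge\Psi$ persists if it holds at time $t_1$.

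Let $R\doteq(N+1)(L+1)$. Any interval of radius $R$ contains $N+1$ intervals of radius $L$ at distance at least $2$ from each other. If it lies in $I(x_0,s)$, one of these is quiet throughout $[t_0,t]$. Using $\nu=0$, we find $y_1\in I(x_0,R)$ with $v\ge\omega(|\cdot-y_1|)$ on $I(y_1,L)$ at all times in $[t_0,t]$.

The first half of $[t_0,t]$ contains a stretch of length $s/(2N+2)-1$ during which $I(x_0,s)$ is quiet. We use $\nu=\nu_0$ on this stretch. For large $D$ we obtain $v\ge-4\delta_0$ on $I(x,R)$ at its end. Using $\nu=0$ again, we find $y_2\in I(x,R)$ with $v\ge\omega(|\cdot-y_2|)$ on $I(y_2,L)$ at time $t-D$.

Finally use $\nu=\nu_0$ from time $t-D$ on. This gives $u\ge-5\delta_0$ on $I(x,\nu_0D/3)$ at time $t-\sqrt D$. For large $D$, the lower version of \eqref{eq:relax} with $M=K+2$ gives $u(t,x)\ge-\delta_0$.
\end{proof}

Theorem \ref{thm:flat}(c) follows from part (b) and Lemma \ref{lem:barrier} with $x_0=x$.

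\section{Proofs of Theorems \ref{thm:q}, \ref{thm:flat} and \ref{thm:double}}\label{S:nuc}

We say that a solution $\varphi$ is \emph{nucleated} at $(t,x)$ if $\varphi(t)\ge1-\delta_0$ on $I(x,R)$.

We will use the usual lower bound from the Cameron--Martin theorem. Suppose that an event has probability tending to one when $\sqrt\e\,\xi$ is replaced by $\sqrt\e\,\xi+g$, for a fixed control $g$ of cost $M$. Then the event has probability at least $e^{-(M+o(1))/\e}$. Under this replacement, the solution from fixed bounded data converges to the controlled deterministic solution, locally uniformly and in probability.

\subsection{The cost of nucleation}

\begin{lemma}\label{lem:arr}
Let $\varphi$ be the solution started from a constant $y$ at time $0$. Let $P(y,\rho)$ be the probability that $\varphi\ge1-3\delta_0$ somewhere in $[0,\rho]\times I(0,\rho)$. Then $P(\delta_0,n^2)\le H^{-0.8}$. If $\e\log\rho_\e\to0$, then $\limsup\e\log P(0,\rho_\e)\le-V$.
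\end{lemma}

\begin{proof}
Take $\alpha=\delta$ in the first case, and $\alpha>0$ arbitrarily small in the second. Then Lemma \ref{lem:iso} applies to $Q=[0,\rho]\times I(0,\rho+C_1(\rho+r))$. Put $\mu\doteq(A+1)(y+\alpha)$, and let $z_\mu,b_\mu,V_\mu$ be as in Lemma \ref{lem:cost}. Then $z_\mu\ge\mu/A\ge y+\alpha$.

Fix $M<V_\mu$ and let $g$ be given by Lemma \ref{lem:iso}. On $Q$ the function $w\doteq\varphi-Z+\Gamma*g$ satisfies
\[
|w-\varphi|\le\alpha,\qquad w(0)\le z_\mu,\qquad\partial_tw\le\partial_x^2w+f(w)+\mu+g .
\]
On $\G$, Lemmas \ref{lem:LC} and \ref{lem:cost}(a) give $\varphi\le b_\mu+\alpha+e^{-r}$ on $[0,\rho]\times I(0,\rho)$. For small $\delta_0$ the right side is less than $1-3\delta_0$, and $V_\mu>0.9V$. Hence $P(y,\rho)\le e^{-M/\e}+\Pro(\G^c)$. Both claims follow, since $V_\mu\to V$ as $\mu\to0$.
\end{proof}

For $z=(t,x)\in\Z^2$, let $\varphi$ be the solution started from $-\delta_0$ at time $t$, with the full noise. It differs from $\varphi_z$ only through the noise outside $I(x,r^3)$. Let $Y$ be the stochastic heat convolution of that noise, started at time $t$. Gronwall's inequality gives, for $t'\in[t,t+r^2]$,
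\[
|\varphi-\varphi_z|(t')\le|Y(t')|+A\int_t^{t'}e^{A(t'-s)}G_{t'-s}*|Y(s)|\,ds .
\]
The expected supremum of $|Y|$ over a cell with times in $[t,t+r^2]$ is at most $Cr$. It is at most $e^{-r^4/C}$ if the cell is within $r^3/2$ of $x$. Therefore, except with probability $e^{-r}$,
\begin{equation}\label{eq:restrict}
|\varphi-\varphi_z|\le e^{-r}\quad\text{on }[t,t+r^2]\times I(x,2r^2).
\end{equation}
We discard the negligible event that this fails for some $z$.

\begin{proof}[Proof of Theorem \ref{thm:q}]
If $z$ is a site, then $\varphi$ reaches $1-3\delta_0$, by \eqref{eq:restrict}. Since $\varphi$ lies below the solution started from $0$, Lemma \ref{lem:arr} gives $\limsup\e\log q\le-V$.

If $\varphi$ is nucleated at $(t',x)$ with $t'\le t+r^2$, then $z$ is a site. Lemma \ref{lem:cost}(b) and the Cameron--Martin bound give $\liminf\e\log q\ge-V$.
\end{proof}

\subsection{Fluctuations die or nucleate}

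\begin{lemma}\label{lem:linger}
One can choose $r=r_\e\ge\e^{-4}$ with $\e\log r\to0$, and a negligible event $\mathcal N$, with the following property. Let $\varphi$ be the solution started from a constant in $[-\delta_0,\delta_0]$ at a stopping time $\sigma$. Outside $\mathcal N$ and a further event of probability at most $\exp(-r^{1/3})$, the following holds. If $(t,x)$ is clean, $\sigma+r\le t\le\sigma+n^2$ and $\varphi(t,x)>\delta_0/2$, then $\varphi$ is nucleated at a point of $[t-r,t]\times I(x,r^2/2)$.
\end{lemma}

\begin{proof}
We prove this for $r=\lceil e^{\eta/\e}\rceil$, with $\eta\in(0,\kappa/10)$ fixed, $\e<\e(\eta)$ and $\Pro(\mathcal N)\le3H^{-11}$. It then suffices to let $\eta$ tend to zero slowly enough with $\e$. Constants in this proof may depend on $\eta$.

\emph{Step 1: states from which nucleation is cheap.} Let $\Ss$ be the set of solutions of $P''+f(P)=0$ with $0\le P\le K$ and $P(0)\ge\theta/2$. It is compact for locally uniform convergence.

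Let $P\in\Ss$. By Lemma \ref{lem:push} and the Cameron--Martin bound, there is an integer $T_P$ with the following property. With probability at least $r^{-1/2}$, the solution started from $P$ is at least $1-\delta_0/2$ on $I(0,R)$ at time $T_P$. Call a function $\zeta$ \emph{ripe at $x$ for $P$} if
\[
e^{AT_P}G_{T_P}*\big(P(\cdot-x)-\zeta\big)_+\le\delta_0/2\quad\text{on }I(x,R).
\]
Suppose that $\varphi(t)$ is ripe at $x$ for $P$. By \eqref{eq:comp}, the conditional probability given the past that $\varphi$ is nucleated at $(t+T_P,x)$ is at least $r^{-1/2}$.

By compactness there are a constant $L$ and a finite set $\Ss_0\subset\Ss$ such that, for small $\e$, the following conditions make $\zeta$ ripe at $x$ for a member of $\Ss_0$. The function $\zeta$ obeys the bound \eqref{eq:tame}, it satisfies $|\zeta|\le K$ on $I(x,r)$, and
\begin{equation}\label{eq:marked}
|\zeta(x+\cdot)-P|\le1/L\text{ on }I(0,L)\text{ for some }P\in\Ss .
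\end{equation}

\emph{Step 2: a compactness argument.} There is $L'$ with the following property. Suppose that $t\in\Z$, that $\varphi(t,x)>\delta_0/2$, and that $-\delta_0\le\varphi\le K$ and $|Z|\le1/L'$ on $[t-L',t]\times I(x,L')$. Then $\varphi(t')$ satisfies \eqref{eq:marked} at $x'$, for some integer $t'\in[t-L',t]$ and some $x'\in I(x,L')$.

Suppose not, and take counterexamples with $L'\to\infty$, centered at $(t,x)$. By interior parabolic estimates for \eqref{eq:v}, a subsequence converges locally uniformly to a solution of the deterministic equation on $(-\infty,0]\times\R$. The limit satisfies the hypotheses of Lemma \ref{lem:hull}, and that lemma gives a contradiction.

\emph{Step 3: many ripe times.} Let $\mathcal N$ be the union of $\G^c$ and the exceptional event of Lemma \ref{lem:sparse} for $\alpha=1/L'$ and a large constant $\rho$, chosen below. We work outside $\mathcal N$. Let $(t,x)$ be as in the statement. By Theorem \ref{thm:flat}(b) and Lemma \ref{lem:barrier},
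\[
-\delta_0\le\varphi\le K\quad\text{on }[t-r/2,t]\times I(x,r^2).
\]
This set is quiet. By \eqref{eq:relax} with $M=K+1$, there are integers $T',L''$ such that a point well inside it at which $\varphi>\delta_0/2$ is preceded by another such point, exactly $T'$ earlier and within distance $L''$. Starting from $(t,x)$, we obtain a chain of $\lfloor r/(3T')\rfloor$ such points.

Attach to each point of the chain its rectangle from Step 2. A cell meets at most $L'+2$ of these rectangles. Any $N(1/L')(L'+2)+1$ consecutive rectangles lie in a rectangle of bounded size, and we take $\rho$ to be this size. Then $|Z|\le1/L'$ on one of them. By Steps 1 and 2, there are at least $r/C$ integer times in $[t-r/2,t]$ at which $\varphi$ is ripe, for a member of $\Ss_0$, at a point of $I(\lfloor x\rfloor,r^2/3)$.

\emph{Step 4: repeated attempts.} Fix $t$ and $\lfloor x\rfloor$, and let $T_*\doteq\max_{P\in\Ss_0}T_P$. Go through the integer times in $[t-r/2,t-T_*]$ that exceed $\sigma$, in increasing order. Start an attempt whenever $\varphi$ is ripe as in Step 3 and no attempt was started in the last $T_*$ time units. These starting times are stopping times.

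By Step 1, each attempt produces a nucleated point in $[t-r,t]\times I(x,r^2/2)$ with conditional probability at least $r^{-1/2}$. So the probability that $r/C$ attempts are started and all fail is at most $\exp(-\sqrt r/C)$. A union bound over the $O(H^2)$ choices of $(t,\lfloor x\rfloor)$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}(d)]
Outside a negligible event, Lemma \ref{lem:linger} holds for the solutions started from $-\delta_0$ at all integer times. Take $k=0$. We first prove the following claim.

\emph{If $(t,x)$ is clean and $u(t,x)>\delta_0$, then there is an integer $t'\in[t-r^2/2,t-r]$ such that either $(t',\lfloor x\rfloor)$ is a site, or $u(t',x')>\delta_0$ at a clean point with $x'\in I(x,r^3)$.}

Let $B\doteq3+\lceil2A/\gamma\rceil$. A cell meets at most two of the sets $[t-B\rho,t-\rho]\times I(x,2r^3)$ with $\rho=rB^i$, $0\le i\le2N$. So one of them is quiet. Fix that $\rho$ and put $t'\doteq t-B\rho+r$. The points of $\{t'\}\times I(x,r^3)$ are clean. Suppose that $u\le\delta_0$ at all of them and that $(t',\lfloor x\rfloor)$ is not a site.

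Let $\varphi^\pm$ be the solutions started from $\pm\delta_0$ at time $t'$. By \eqref{eq:restrict}, $\varphi^-$ is not nucleated in $[t',t]\times I(x,r^2/2)$. Lemma \ref{lem:linger} therefore gives $\varphi^-(t,x)\le\delta_0/2$.

By \eqref{eq:relax}, $|\varphi^\pm|\le\delta_*$ on $[t',t-\rho]\times I(x,r^3)$. Apply Lemma \ref{lem:LC} to $\varphi^+-\varphi^-$, first with $\alpha=-\gamma$ up to time $t-\rho$ and then with $\alpha=A$. The result is
\[
(\varphi^+-\varphi^-)(t,x)\le e^{A\rho}\big(2\delta_0e^{-\gamma(B-2)\rho}+e^{-r^2}\big)+e^{-r}=o(1).
\]
With \eqref{eq:local}, this gives $u(t,x)\le\delta_0/2+o(1)$, a contradiction. The claim is proved.

Now suppose that (d) fails. Apply the claim repeatedly, until the time falls in $[t_0+r^2/2,t_0+r^2]$. The total displacement is at most $r^2s$, so the first alternative never occurs. We reach a point at which $u>\delta_0$. This contradicts \eqref{eq:relax}, because $[t_0,t_0+r^2]\times I(x,r^3s)$ is quiet.
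\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}(e)]
By Definition \ref{def:site}, \eqref{eq:restrict} and \eqref{eq:local}, we have $u(t')\ge k+1-3\delta_0$ on $I(x',R)$ for some $t'\in[t_0,t_0+r^2]$ and $x'\in I(x_0,r^2)$. Since $W=o(n^2)$, Lemma \ref{lem:barrier} applies at level $k+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:double}]
Let $\sigma$ be the first time at which $\varphi$ reaches $1-\delta_0$ on $I(x_0,rn)$. By Lemma \ref{lem:arr}, $\Pro(\sigma\le t_0+10n)\le H^{-0.8}$. At the clean points in question with $t<\sigma$, Lemma \ref{lem:linger} gives $\varphi\le\delta_0/2$. This proves the case $m=0$.

On $\{\sigma\le t_0+10n\}$, let $\varphi'$ be the solution started from $-\delta_0$ at time $\sigma$. By \eqref{eq:local}, $\varphi\le1+\varphi'+e^{-r}$ on $[\sigma,t_0+10n]\times I(x_0,1)$. By the strong Markov property and Lemma \ref{lem:arr}, the conditional probability that $\varphi'$ reaches $1-\delta_0$ in $[\sigma,\sigma+10n]\times I(x_0,rn)$ is at most $H^{-0.8}$.

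If it does not, then $\varphi'\le\delta_0/2$ at the clean points in question with $t\ge\sigma$. This follows from Lemma \ref{lem:linger} if $t\ge\sigma+r$, and from \eqref{eq:relax} otherwise. The case $m=1$ follows.
\end{proof}

\section{Proof of Theorem \ref{thm:kink}}\label{S:kink}

\subsection{One step of a kink}

We use the orbital stability of the kink \cite{FM,Sat}; see also \cite[Section 5.4]{He}. There are $\delta_1,\gamma_1,C>0$ with the following property. If $\zeta$ is bounded and uniformly continuous and $d\doteq\|\zeta-U\|_\infty\le\delta_1$, then the deterministic solution started from $\zeta$ stays within $Cde^{-\gamma_1t}$ of $U(\cdot-ct-x_0)$, for some $|x_0|\le Cd$. We require $3\delta_0\le\delta_1$.

Choose $L$ with $U(L)\le\delta_0$ and $U(-L)\ge1-\delta_0$. Fix an integer $C_2\ge2C_1+2c+2$. For $(t,X)\in\Z^2$, let $\psi^\pm$ be the solutions started at time $t$ from $U(\cdot-X\mp L)\pm2\delta_0$. Then
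\[
\psi^+(t)\ge\one\{\cdot\le X\}+\delta_0,\qquad\psi^-(t)\le\one\{\cdot\le X\}-\delta_0 .
\]
For an integer $s\in[r,2S]$, define two integers in $[-C_2s,C_2s]$:
\begin{align*}
Y^+(s)&\doteq\min\{j:\psi^+(t+s)\le\delta_0/2\text{ on }(X+j,X+C_2s]\},\\
Y^-(s)&\doteq\max\{j:\psi^-(t+s)\ge1-\delta_0/2\text{ on }(X-C_2s,X+j]\}.
\end{align*}
They depend only on the noise during $[t,t+s]$, and their laws do not depend on $(t,X)$.

Let $J\supset I(X,2C_2s)$ be an interval such that $[t,t+s]\times J$ is quiet. On $\G$, every solution satisfies
\begin{equation}\label{eq:step}
u(t)\le\one\{\cdot\le X\}+\delta_0\text{ on }J\quad\Longrightarrow\quad u(t+s)\le\one\{\cdot\le X+Y^+(s)\}+\delta_0\text{ on }J',
\end{equation}
where $J'$ is $J$ shortened by $C_2s$ at both ends. Indeed, on $(X+Y^+(s),X+C_2s]$ this follows from \eqref{eq:local}, and elsewhere from \eqref{eq:relax}. In the same way, the lower bound $\one\{\cdot\le X\}-\delta_0$ becomes $\one\{\cdot\le X+Y^-(s)\}-\delta_0$.

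\begin{lemma}\label{lem:track}
Suppose that $\G$ occurs and that $|Z|\le\delta'\le\delta$ on $[t,t+s]\times I(X,rs)$. Then there are numbers $y^\pm$ with $|y^\pm-cs|\le C+C\delta's$ such that
\[
|\psi^\pm(t+s)-U(\cdot-X-y^\pm)|\le\delta_0/4\quad\text{on }I(X,2C_2s).
\]
Consequently $|Y^\pm(s)-y^\pm|\le C$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:LC} we may replace $Z$ in \eqref{eq:v} by a continuous function that equals $Z$ on the rectangle and is bounded by $\delta'$ everywhere. Fix $T_0$ with $Ce^{-\gamma_1T_0}\le1/2$, where $C$ is the constant in the stability estimate. Over a time $T_0$, the distance $d$ from $v$ to a translate of $U$ becomes at most $d/2+C\delta'$. Meanwhile the translate moves by $cT_0+O(d)$.

Initially $d\le3\delta_0$. We iterate, and use that $\delta$ is small compared with $\delta_0$. The last assertion holds because $U$ is decreasing from $1$ to $0$.
\end{proof}

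\subsection{The two drifts agree}

\begin{lemma}\label{lem:drifts}
We have $\E Y^+(S)\le\E Y^-(S)+Cr$.
\end{lemma}

\begin{proof}
Take $t=0$. Let $\psi$ be the solution $\psi^+$ with $X=0$. Let $\tilde\psi$ be the solution $\psi^-$ with $X=X_0\doteq6C_1r$, and let $\tilde Y$ be its displacement $Y^-(S)$. Let $\mathcal Q$ be the event that $\G$ occurs and $[0,S]\times I(0,2rS)$ is quiet. By \eqref{eq:kappa}, $\Pro(\mathcal Q^c)\le2/n$.

On $\mathcal Q$, \eqref{eq:relax} gives the following bounds on $[0,r]\times I(0,rS)$. We have $\psi\le1+\delta_*$ and $\tilde\psi\ge-\delta_*$ throughout. To the right of $X_0/2$ we have $\psi\le\delta_*$, and to the left of $X_0/2$ we have $\tilde\psi\ge1-\delta_*$. So wherever $\psi>\tilde\psi$, both are within $\delta_*$ of the same integer. Lemma \ref{lem:LC} with $\alpha=-\gamma$ gives
\[
\psi(r)-\tilde\psi(r)\le2e^{-\gamma r}+e^{-r}\quad\text{on }I(0,rS/2).
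\]

Let $\zeta\doteq\min(\psi(r),\tilde\psi(r))$ on $I(0,rS/2)$, and $\zeta\doteq\psi(r)$ elsewhere. Let $\psi'$ be the solution started from $\zeta$ at time $r$. Define $Y'$ from $\psi'(S)$ in the way that $Y^+(S)$ is defined from $\psi(S)$. Since $\psi\le\tilde\psi+2$, we have $\psi-2\le\psi'\le\psi$, so $\psi'$ obeys \eqref{eq:tame}. On $\mathcal Q$, \eqref{eq:local} gives $\psi'(S)\le\tilde\psi(S)+e^{-r}$ on $I(0,C_2S)$. Lemma \ref{lem:track} then gives $Y'\le X_0+\tilde Y+C$. Hence
\[
\E Y'\le\E Y^-(S)+Cr .
\]

It remains to compare $Y'$ with $Y^+(S)$. Condition on the past at time $r$, and put $d\doteq\zeta-\psi(r)$. Let $w(r+\tau)\doteq(1-\tau)G_\tau*d$ for $0\le\tau\le1$, and $w\doteq0$ afterwards. Then $\psi+w$ starts from $\zeta$ and equals $\psi$ after time $r+1$. It solves \eqref{eq:spde} with the additional adapted forcing
\[
g\doteq\big(f(\psi)-f(\psi+w)-G_\tau*d\big)\one_{0\le\tau\le1},\qquad\|g\|_2\le(A+1)\|d\|_2 .
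\]
By Girsanov's theorem and Pinsker's inequality, the conditional laws of $\psi(S)$ and $\psi'(S)$ are within $C\e^{-1/2}\|d\|_2$ in total variation. On $\mathcal Q$ we have $\|d\|_2\le e^{-r/C}$. Both displacements are bounded by $C_2S$, so
\[
|\E Y^+(S)-\E Y'|\le CS\big(\e^{-1/2}e^{-r/C}+1/n\big)\le1 .\qedhere
\]
\end{proof}

Define
\[
c_\e\doteq S^{-1}\,\E Y^-(S).
\]

\begin{lemma}\label{lem:quiet}
The following holds outside a negligible event. Let $(t,X)\in\Z^2$ and let $s\in[r,2n]$ be an integer. Let $J\supset I(X,rn)$ be an interval such that $[t,t+s]\times J$ is quiet, and let $J'$ be $J$ shortened by $C_2s$ at both ends. Then every solution satisfies
\[
u(t)\le\one\{\cdot\le X\}+\delta_0\text{ on }J\quad\Longrightarrow\quad u(t+s)\le\one\{\cdot\le X+c_\e s+r^2S^2\}+\delta_0\text{ on }J' .
\]
Likewise, the lower bound $\one\{\cdot\le X\}-\delta_0$ on $J$ becomes $\one\{\cdot\le X+c_\e s-r^2S^2\}-\delta_0$ on $J'$. Moreover $c_\e\to c$.
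\end{lemma}

\begin{proof}
Let $X_0^\pm\doteq X$. Obtain $X_{i+1}^\pm$ by adding to $X_i^\pm$ the displacement $Y^\pm(S)$ at the point $(t+iS,X_i^\pm)$. Since $X_i^\pm$ is determined by the past, these are random walks with independent, identically distributed steps bounded by $C_2S$.

By Hoeffding's inequality, each walk stays within $rS^2$ of its mean for $2S^2$ steps, except with probability $e^{-r^2/C}$. Outside a negligible event this holds for all $(t,X)$. By Lemma \ref{lem:drifts},
\[
X_i^+\le X+c_\e iS+CrS^2,\qquad X_i^-\ge X+c_\e iS-rS^2,\qquad i\le2S^2 .
\]
Now iterate \eqref{eq:step} and its lower version, ending with one step whose length lies in $[r,2S]$. This proves the two implications.

For the last claim, \eqref{eq:tail} and Lemma \ref{lem:track} with $\delta'$ arbitrarily small show that $\E Y^\pm(r)/r\to c$. Start the solution from $\one\{\cdot\le0\}$ and run it for time $n$. The rectangle involved is quiet with probability tending to one. Iterating \eqref{eq:step} and its lower version with steps of length $r$ places the transition from $1$ to $0$ at $(c+o(1))n$, in probability. The first part of the lemma places it at $(c_\e+o(1))n$. Hence $c_\e\to c$.
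\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kink}]
Take $k=0$ and consider (b). The times in $[t_0,t]$ at which $I(x,W)$ is not quiet are later than $t_0+r^2$ and are covered by $N$ unit intervals. So we can cut $[t_0,t]$, at integer times, into at most $2N+2$ intervals of two kinds.
\begin{itemize}
\item A \emph{quiet interval} has length at least $r$, and $I(x,W)$ is quiet throughout it.
\item A \emph{crossing interval} has length between $r^2$ and $Cr^2$, and $I(x,W)$ is quiet during its first $r^2$ time units. Unless it is the last interval, $I(x,W)$ is also quiet during its final $r$ time units.
\end{itemize}
We can arrange that the last interval is a crossing interval.

We propagate a bound $u\le\one\{\cdot\le X\}+\delta_0$ on an interval $J$, starting from $X=\lceil x-c^+(t-t_0)\rceil$ and $J=I(x,W)$. Across a quiet interval of length $s$, Lemma \ref{lem:quiet} increases $X$ by at most $c_\e s+r^2S^2+1$. Across a crossing interval we apply Theorem \ref{thm:flat}(d) at level $1$, and also at level $0$ to the points on the right of $X+Cr^5$. This increases $X$ by at most $Cr^5$.

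In total $J$ is shortened by $O(n)=o(W)$. At the beginning of the last interval,
\[
X\le x-c^+(t-t_0)+c_\e(t-t_0)+Cr^2S^2\le x-S^{5/2}+Cr^2S^2 .
\]
A final application of Theorem \ref{thm:flat}(d) at the clean point $(t,x)$ gives $u(t,x)\le\delta_0$.

Part (a) is proved in the same way, with Theorem \ref{thm:flat}(c) in place of (d). The mirror statements follow from the reflection invariance of the noise and of Definition \ref{def:site}.
\end{proof}

\section{Proof of Theorem \ref{thm:drift}}\label{S:drift}

Throughout this section $u(0)=0$. Put
\[
T_1\doteq\lfloor e^{a/(8\e)}\rfloor,\qquad t_1\doteq T_1\ell_\e,\qquad t_2\doteq T_1^2t_1 .
\]
Note that $t_2\le H/2$. We first prove a crude bound that also holds when the coupling fails.

\begin{lemma}\label{lem:crude}
Outside a negligible event, $|u(t_1,x)|\le T_1^{5/2}$ for $|x|\le1$.
\end{lemma}

\begin{proof}
The expected number of sites in $[0,t_1]\times I(0,r^5t_1)$ is $T_1^2e^{o(1/\e)}$. Split the lattice into $O(r^6)$ classes, within each of which the events of being a site are independent. Chernoff's bound shows that, outside a negligible event, this rectangle contains at most $T_1^{9/4}$ sites.

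Define the height of a point $z$ as $\lceil u(z)-\delta_0\rceil$. Let $z=(t,x)$ with $t>3n$. Choose $t_0$ as in \eqref{eq:t0}, and let $z'$ be a point of maximal height in $\{t_0\}\times I(x,W)$. The point $z'$ is clean. By Theorem \ref{thm:flat}(b), the height of $z$ exceeds that of $z'$ by at most $K$. By part (d), it does not exceed it at all if $z$ is clean and $[t_0,t]\times I(x,W)$ contains no site.

Iterate from $(t_1,x)$ until the time is at most $3n$, where the height is at most $K$. Each site is counted at most twice. Hence $u(t_1,x)\le K(2T_1^{9/4}+2)+1$. The same iteration with part (c) gives $u(t_1,x)\ge-K$.
\end{proof}

\begin{lemma}\label{lem:conc}
For each $\beta>0$,
\[
\Pro\Big(\sup_{|x|\le1}|u(t_2,x)-2T_1^3|>2\beta T_1^3\Big)\le t_2^{-7}.
\]
\end{lemma}

\begin{proof}
Consider a Poisson number of uniform points in a square, with mean $m^2$. The longest increasing chain differs from $2m$ by more than $\beta m$ with probability at most $e^{-m/C}$, for large $m$ \cite{DZ,Sep}. For $x\in[0,1]$, the height $\mathfrak h(T_1,x)$ is at least the length of the longest chain from $(0,0)$ to $(T_1-1,0)$. It is at most the length of the longest chain from one of the points $(-1,j)$, $j\in\Z$, $|j|\le T_1+2$, to $(T_1+1,0)$. Hence
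\[
\Pro\Big(\sup_{x\in[0,1]}|\mathfrak h(T_1,x)-2T_1|>\beta T_1/2\Big)\le e^{-T_1/C}.
\]

Let $u_i$ be the solution started from $0$ at time $it_1$, and put
\[
X_i\doteq\sup_{|x|\le3C_1t_2}\big|u_i((i+1)t_1,x)-2T_1\big|,\qquad0\le i<T_1^2 .
\]
The $X_i$ are independent. Theorem \ref{thm:main} and the last display give $\Pro(X_i>\beta T_1)\le2e^{-a/\e}$. Since $T_1^2\le e^{a/(4\e)}$, there is a constant $N_1$ such that, outside a negligible event, at most $N_1$ of the $X_i$ exceed $\beta T_1$. By Lemma \ref{lem:crude} and a union bound, all $X_i$ are at most $2T_1^{5/2}$, except with probability $O(H^{-8})$.

In each time interval we compare $u$ with integer shifts of $u_i$, using \eqref{eq:local}. On $\G$ this gives
\[
\sup_{|x|\le1}|u(t_2,x)-2T_1^3|\le\sum_i(X_i+2)\le\beta T_1^3+2N_1T_1^{5/2}+2T_1^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:drift}]
Fix $\beta$ and a small $\e$. Write $t\doteq t_2$ and $M\doteq2(1+\beta)T_1^3$. Now let $u_i$ be the solution started from $0$ at time $it$, and put
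\[
E_{i,j}\doteq\sup_{x\in[j,j+1]}\big(u_i((i+1)t,x)-M\big)_+,\qquad\rho_i(x)\doteq\sup_y\Big(u(it,y)-\frac{|x-y|}t\Big).
\]
The function $\rho_i$ is finite, $1/t$-Lipschitz and stationary in $x$. It is independent of $(E_{i,j})_j$.

The solution $u_i$ differs from a Gaussian stochastic convolution by at most $t\sup|f|$. Hence $\E e^{2E_{i,j}/t}\le C$. Lemma \ref{lem:conc} and the Cauchy--Schwarz inequality give
\[
\E\big(e^{E_{i,j}/t}-1\big)\le Ct^{-7/2}.
\]

Let $k\doteq\lceil\rho_i(y)+C_1\rceil$. Then $u(it,y')-k\le|y'-y|\one\{|y'-y|>C_1t\}$ for all $y'$. By \eqref{eq:comp}, for $0\le s\le t$,
\begin{equation}\label{eq:env}
u(it+s,y)\le\rho_i(y)+C_1+2+u_i(it+s,y).
\end{equation}
Put $a_j\doteq\rho_i(j)-|j|/t$, so that $a_j\le\rho_i(0)$. By \eqref{eq:env}, $\rho_{i+1}(0)\le M+C+\sup_j(a_j+E_{i,j})$. Therefore
\[
e^{\rho_{i+1}(0)/t}\le e^{(M+C)/t}\Big(e^{\rho_i(0)/t}+\sum_je^{a_j/t}\big(e^{E_{i,j}/t}-1\big)\Big).
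\]
Take expectations, and use independence, stationarity and $\sum_je^{-|j|/t^2}\le Ct^2$. We obtain
\[
\E e^{\rho_{i+1}(0)/t}\le e^{(M+C)/t}\big(1+Ct^{-3/2}\big)\,\E e^{\rho_i(0)/t}.
\]
By Markov's inequality and the Borel--Cantelli lemma, $\limsup_i\rho_i(0)/i\le M+C+1$ almost surely.

The variables $\sup_{0\le s\le t}|u_i(it+s,0)|$ are identically distributed and integrable, so they are $o(i)$. Thus \eqref{eq:env} gives
\[
\limsup_{s\to\infty}\frac{u(s,0)}s\le\frac{M+C+1}{t_2}=\big(1+\beta+o(1)\big)\frac2{\ell_\e}.
\]
The lower bound follows from the same argument applied to $-u$, with $M=-2(1-\beta)T_1^3$. Finally $2/\ell_\e=\sqrt{2c_\e\lambda_\e}$ and $c_\e\to c$, and $\beta$ is arbitrary.
\end{proof}

\section{Fluctuations and exit times}\label{S:exit}

We use two known facts about $\mathfrak h$. As $t\to\infty$,
\begin{equation}\label{eq:GOE}
\Pro\big(\mathfrak h(t,0)\le2t+2^{-2/3}st^{1/3}\big)\longrightarrow F_1(s),
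\end{equation}
by \cite{BR,PS}. By \cite{BFS}, the finite dimensional distributions of $t^{-1/3}(\mathfrak h(t,t^{2/3}x)-2t)$ converge to those of $2^{1/3}\mathcal A_1(2^{-2/3}x)$.

\begin{proof}[Proof of Theorem \ref{thm:kpz}]
Let $h$ be as in Theorem \ref{thm:main}, with $h_0=0$. Since $\lambda_\e c_\e\ell_\e^2=2$, the field $h(\ell_\e t,c_\e\ell_\e x)$ has the law of $\mathfrak h$. Part (b) follows at once from \eqref{eq:main}.

For (c), put $t\doteq m/2-sm^{1/3}/4$. Then $m=2t+(2^{-2/3}s+o(1))t^{1/3}$. The function $h(\cdot,0)$ is nondecreasing. So, outside the event in \eqref{eq:main},
\[
\{h(\ell_\e t,0)<m-K_0\}\subset\{\tau_m>\ell_\e t\}\subset\{h(\ell_\e t,0)<m+K_0\}.
\]
Now apply \eqref{eq:GOE} and the continuity of $F_1$.

For (a), fix $t>0$, $x\in\R$ and $\alpha\in(0,\delta)$, and let $z\doteq(\ell_\e t,c_\e\ell_\e x)$. With probability tending to one, $z$ is farther than $\Delta$ from the boundaries of all cones, and $|Z|\le\alpha$ within distance $r^4$ of $z$. On this event $h^\pm=h(z)$ near $z$. Apply \eqref{eq:ind} at time $\lfloor\ell_\e t\rfloor-r$, and then \eqref{eq:relax}. This gives $|u(z)-h(z)|\le C\alpha+o(1)$. Hence $u(z)-h(z)\to0$ in probability.
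\end{proof}

\section{Example}\label{S:example}

Consider the overdamped sine-Gordon equation with driving force $\mathsf F\in(0,1)$ and temperature $\Theta$,
\[
\partial_t\phi=\partial_x^2\phi-\sin\phi+\mathsf F+\sqrt{2\Theta}\,\xi .
\]
Let $\phi_0\doteq\arcsin\mathsf F$. Then $u\doteq(\phi-\phi_0)/(2\pi)$ solves \eqref{eq:spde} with
\[
\e=\frac{\Theta}{2\pi^2},\qquad f(u)=\frac{\mathsf F-\sin(\phi_0+2\pi u)}{2\pi}.
\]
Assumption \ref{assum:f} holds for every $\mathsf F\in(0,1)$. In these variables $V/\e=\mathcal E/\Theta$, where
\[
\mathcal E\doteq2\int_{\phi_0}^{\phi_1}\sqrt{2\big(\cos\phi_0-\cos\phi-\mathsf F(\phi-\phi_0)\big)}\,d\phi
\]
is the energy of the critical nucleus. Here $\phi_1$ is the first zero of the integrand above $\phi_0$.

By Theorem \ref{thm:drift}, the phase of the infinite chain advances with velocity
\[
(1+o(1))\,2\pi\sqrt{2c\lambda_\e}=e^{-(\mathcal E/2+o(1))/\Theta},
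\]
as predicted in \cite{BL}. Theorem \ref{thm:kpz} confirms the KPZ fluctuations predicted in \cite{KS}, in an exponentially long range of times at low temperature.

\appendix

\section{The deterministic equation}\label{S:app}

This appendix concerns
\begin{equation}\label{eq:det}
\partial_t\varphi=\partial_x^2\varphi+f(\varphi)+g,
\end{equation}
with $g=0$ unless a control is mentioned. A \emph{steady state} is a bounded solution of $P''+f(P)=0$.

Every steady state $P$ that is not an integer constant is unstable. By this we mean that $\partial_x^2+f'(P)$ has a positive principal Dirichlet eigenvalue on some bounded interval. This is clear for the constants $k+\theta$. The values $F(k)=kF(1)$ are distinct, so there are no heteroclinic orbits, and a nonconstant $P$ is periodic or homoclinic. Then $P'$ is a periodic or square integrable eigenfunction with eigenvalue $0$. It changes sign, so the top of the spectrum is positive.

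It follows that \emph{a bounded solution that is strictly monotone in time converges locally uniformly to an integer}. Indeed, suppose that it increases to an unstable steady state $P$. Let $e$ be the principal Dirichlet eigenfunction, extended by zero. For small $\alpha>0$, the function $P-\alpha e$ is a supersolution that lies above the solution at time $1$. This contradicts the convergence to $P$. The decreasing case is the same.

\begin{lemma}\label{lem:push}
Let $P\ge0$ be a nonzero steady state and let $\eta>0$. There is a control of cost less than $\eta$ for which the solution of \eqref{eq:det} started from $P$ satisfies $\liminf_{t\to\infty}\inf_J\varphi(t)\ge1$ for every bounded interval $J$.
\end{lemma}

\begin{proof}
If $P$ is an integer, take $g=0$. Otherwise let $e$ be as above, so that $P+\alpha e$ is a subsolution for small $\alpha>0$. Take any smooth nonzero $g\ge0$ of small cost, with compact support in $(0,1)\times\R$. By the strong maximum principle, $\varphi(1)\ge P+\alpha e$ for small $\alpha$. The solution started from $P+\alpha e$ is bounded and strictly increasing. It therefore converges to an integer, which is at least $1$.
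\end{proof}

The proof of the next lemma uses a weighted energy, in the manner of Gallay and Slijep\v cevi\'c \cite{GS}.

\begin{lemma}\label{lem:hull}
Let $\varphi$ solve \eqref{eq:det} on $(-\infty,0]\times\R$, with $-\delta_0\le\varphi\le K$ and $\varphi(0,0)>0$. There are integers $t_m\to-\infty$, points $x_m$ and a steady state $P$ with $0\le P\le K$ and $P(0)\ge\theta/2$, such that $\varphi(t_m,x_m+\cdot)\to P$ locally uniformly.
\end{lemma}

\begin{proof}
Comparison with spatially constant solutions shows that $\varphi\ge0$, and that $\sup\varphi(t)>\theta/2$ for all sufficiently negative $t$. So translates of $\varphi$, with times tending to $-\infty$, converge to a nonzero solution $w$ on $\R^2$ with $0\le w\le K$. A nonzero steady state $P\ge0$ has $\sup P\ge\theta$. It therefore suffices to find a nonzero steady state among the limits of translates of $w$.

Suppose that there is none. By compactness there is $L$ such that
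\[
w(z)\ge\delta_*\quad\Longrightarrow\quad\iint_{z+[-L,L]^2}w_t^2\ge1/L .
\]
Let $\chi\doteq e^{-\alpha(|t|+|x|)}$ with $0<\alpha\le1$. Then $\iint\chi\one\{w\ge\delta_*\}\le C\iint\chi w_t^2$, with $C$ independent of $\alpha$.

Multiply the equation by $\chi w$, integrate, and use $-wf(w)\ge\gamma w^2-C\one\{w\ge\delta_*\}$. For small $\alpha$ this gives
\[
\iint\chi(w_x^2+w^2)\le C\iint\chi w_t^2 .
\]
Next multiply the equation by $\chi w_t$ and integrate. Since $|F(w)|\le Cw^2$, we get
\[
\iint\chi w_t^2=\iint\chi_t\big(\tfrac12w_x^2-F(w)\big)-\iint\chi_xw_xw_t\le C\alpha\iint\chi(w_x^2+w^2+w_t^2)\le C\alpha\iint\chi w_t^2 .
\]
For small $\alpha$ this forces $w_t=0$. Then $w$ is itself a nonzero steady state, a contradiction.
\end{proof}

For small $\mu\ge0$, let $z_\mu$ be the zero of $f+\mu$ near $0$, and put $F_\mu(y)\doteq\int_{z_\mu}^y(f+\mu)$. Let $b_\mu$ be the zero of $F_\mu$ near $b$, and put $V_\mu\doteq4\int_{z_\mu}^{b_\mu}\sqrt{-2F_\mu}$. Then $V_\mu\to V$ and $b_\mu\to b$ as $\mu\to0$.

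\begin{lemma}\label{lem:cost}
\begin{enumerate}[(a)]
\item Let $\varphi$ solve \eqref{eq:det} with $f+\mu$ in place of $f$, with $\varphi(0)=z_\mu$ and a control of cost less than $V_\mu$. Then $\varphi<b_\mu$ at all times.
\item For each $\eta>0$ there is a control of cost less than $V+\eta$ for which the solution of \eqref{eq:det} started from $-\delta_0$ exceeds $1-\delta_0/2$ on $I(0,R)$ at some time.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The function $\varphi-z_\mu$ is continuous in time with values in $H^1(\R)$. The energy $\mathcal H(\varphi)\doteq\int(\frac12\varphi_x^2-F_\mu(\varphi))\,dx$ satisfies
\[
\frac d{dt}\mathcal H(\varphi)=-\|\varphi_t\|_2^2+\langle g,\varphi_t\rangle\le\tfrac14\|g(t)\|_2^2 .
\]
Thus the cost is at least $2\mathcal H(\varphi(t))$ for every $t$. At the first time when $\max\varphi=b_\mu$, we have $F_\mu(\varphi)\le0$ everywhere. At that time
\[
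\mathcal H(\varphi)\ge\int|\varphi_x|\sqrt{-2F_\mu(\varphi)}\,dx\ge V_\mu/2 .
\]
So the cost would be at least $V_\mu$.

(b) Now $\mu=0$. Let $P$ be the even homoclinic steady state with $P(0)=b$. Then $\mathcal H(P)=V/2$. Let $e>0$ be the principal eigenfunction of $\partial_x^2+f'(P)$ in $L^2(\R)$. Its eigenvalue is positive, and it decays faster than $P$. For small $\alpha>0$, the function $P-\alpha e$ is a nonnegative strict supersolution, and $P+\alpha e$ is a strict subsolution.

The solution $w$ started from $P-\alpha e$ decreases to $0$. The convergence holds in $L^2$ by domination, and hence in $H^2$ by parabolic smoothing. For large $t_1$, follow this path.
\begin{itemize}
\item Go linearly from $0$ to $w(t_1)$ in unit time. The cost is $O(\|w(t_1)\|_{H^2}^2)$.
\item Follow $w$ backwards in time to $P-\alpha e$. The control is twice the time derivative of the path, and its cost is $2\mathcal H(P-\alpha e)-2\mathcal H(w(t_1))$.
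\item Go linearly to $P+\alpha e$ in unit time. The cost is $O(\alpha^2)$.
\item Use no control. The solution increases to $1$, locally uniformly.
\end{itemize}
The total cost is less than $V+\eta$ when $\alpha$ is small and $t_1$ is large. To start from $-\delta_0$, first wait without control until the solution is uniformly close to $0$. Continuous dependence on the data over the remaining finite time completes the proof.
\end{proof}

\end{document}
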